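\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\st}{st}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title[The Schrijver--Seymour conjecture]
{The Schrijver--Seymour conjecture on the weights of matroid bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a matroid whose elements have weights in an abelian group $G$, let $E_g$ be the set of elements of weight $g$, and let $W$ be the set of weights of the bases of $M$. In 1990 Schrijver and Seymour conjectured that $|W|\geq \sum_{g\in G}\rk(E_g)-\rk(M)+1$ whenever $W$ has trivial stabilizer. This is the analogue of Kneser's addition theorem for matroids. It has been known for some groups, such as cyclic groups of prime power order, and for matroids obtained from uniform ones by adding parallel elements. We prove the conjecture for all matroids and all abelian groups, in a stronger form which counts the weights in any single coset of a finite subgroup.
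\end{abstract}

\maketitle

\section{Introduction and main results}

Let $G$ be an additive abelian group, $M$ a matroid on a finite set $E$ with rank function $\rk$, and $w\colon E\to G$ a map. The {\sl weight} of a base is the sum of the weights of its elements, and $w(M)$ denotes the set of weights of all bases. For $A\subseteq G$ let $\st(A)=\{g\in G: g+A=A\}$. For a subgroup $H$ of $G$ put
\[
\rho_H=\sum_{Q\in G/H}\rk\bigl(w^{-1}(Q)\bigr)-\rk(M).
\]
If $M$ is a direct sum of matroids of rank one, then $w(M)$ is a sumset, and Kneser's theorem says that
\begin{equation}\label{SS}
|w(M)|\geq |H|(\rho_H+1),\qquad\mbox{where } H=\st(w(M)).
\end{equation}
Schrijver and Seymour \cite{SS}, in their study of spanning trees of different weights, conjectured that \eqref{SS} holds for every matroid. They stated it for trivial $H$; the equivalent form \eqref{SS} is from \cite{DGM}. The conjecture has been confirmed in the following cases:
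\begin{enumerate}
\item $G$ has prime order (Schrijver and Seymour \cite{SS});
\item $G$ is cyclic, and its order is a prime power or a product of two primes (DeVos, Goddyn and Mohar \cite{DGM});
\item $M$ is a uniform matroid with parallel elements added \cite{DGM}.
\end{enumerate}
The problem has lately received attention in combinatorial optimization, since Liu and Xu \cite{LX} showed that it implies a proximity theorem for bases of prescribed weight (see also \cite{HIMOS,GMOSY}). Liu, Oki and Xu \cite{LOX} have just obtained the proximity theorem by another route, and they still record \eqref{SS} as a conjecture. We prove it in general.

\begin{theorem}\label{main}
Inequality \eqref{SS} holds for every matroid $M$, every abelian group $G$ and every map $w\colon E\to G$.
\end{theorem}

The induction needs, and gives, the following local version.

\begin{theorem}\label{local}
Let $K$ be a finite subgroup of $G$, let $T$ be a coset of $K$ that meets $w(M)$, and let $J=\st(w(M)\cap T)$. Then
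\[
|w(M)\cap T|\geq |J|(\rho_J+1)-|K|\rho_K .
\]
\end{theorem}

Theorem~\ref{main} immediately gives a criterion of additive basis type.

\begin{cor}
Let $G$ be finite. If $\rho_H\geq [G:H]-1$ for every proper subgroup $H$, then $w(M)=G$.
\end{cor}

Our argument resembles in outline the method by which Gao, Li, Qu and Wang \cite{GLQW} show that long regular sequences are additive bases. They split a sequence into blocks, use the fact that every partial sumset has trivial stabilizer, and add up the contributions of the blocks by Kneser's theorem. We split blocks off a matroid, one element at a time, by the contraction step of \cite{SS}. If some block can be split off without creating a stabilizer, the induction continues, and it ends in Kneser's theorem. The new difficulty is that every block may be periodic. To handle it we prove a second inequality along with the first (Proposition~\ref{prop}(B)), which limits the effect of a single contraction, and we compare different periods by submodularity. Adjoining the complement of the sumset as a further summand, and then saturating, is a familiar device; see for instance \cite{BDM}.

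\section{Notations and Preliminaries}

The letters $H,J,K,P$ denote finite subgroups of $G$, the trivial subgroup is written $0$, and $J<K$ means that $J$ is a proper subgroup of $K$. A set $A$ is {\it $K$-periodic} if $A+K=A$, and then so is every sumset $A+A'$. If $Q$ is a coset of $H$ and $\emptyset\neq A\subsetneq Q$, then
\begin{equation}\label{compl}
A-(Q\setminus A)=H\setminus \st(A),
\end{equation}
because $h\in H$ is missing from the left side exactly when $A-h\subseteq A$.

\begin{lemma}[Kneser, see {\cite[Chapter 4]{Na}}]\label{Kneser}
If $A_1,\ldots,A_t$ are nonempty finite subsets of $G$ and $\st(A_1+\cdots+A_t)=0$, then $|A_1+\cdots+A_t|\geq 1+\sum_{i}(|A_i|-1)$.
\end{lemma}

For matroids we follow \cite{Ox}, and $\cl$ is the closure operator. It is convenient to allow an element to have several weights, or none. A {\it system} $\cM$ is a matroid $M$ with subsets $V_g$ $(g\in G)$ of its ground set, almost all of them empty. Write $V_S=\bigcup_{g\in S}V_g$ for $S\subseteq G$, and
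\begin{align*}
W(\cM)&=\{g_1+\cdots+g_r:\ \{b_1,\ldots,b_r\}\mbox{ is a base and } b_i\in V_{g_i}\},\\
\rho_K(\cM)&=\sum_{Q\in G/K}\rk(V_Q)-\rk(M).
\end{align*}
A weighted matroid is the system with $V_g=w^{-1}(g)$. We use the following constructions.
\begin{itemize}
\item Direct sums, for which $W(\cM\oplus\cM')=W(\cM)+W(\cM')$.
\item A nonempty finite set $A\subseteq G$ is regarded as a system of rank one, whose only element lies in $V_g$ exactly when $g\in A$.
\item The contraction $\cM/b$ keeps the ground set and the sets $V_g$, and has rank function $X\mapsto \rk(X\cup b)-\rk(b)$. Thus contracting a loop changes nothing. We write $\cM/eb$ for $(\cM/e)/b$.
\item The reduction modulo $J$ is the system $(V_Q)_{Q\in G/J}$ over $G/J$. Its weight set is the image of $W(\cM)$, and it has the same $\rho_K$ for $K\geq J$.
\end{itemize}

For $J\leq K$ define the {\it excess}
\begin{align*}
x(\cM;J,K)&=|J|\rho_J(\cM)-|K|\rho_K(\cM)\\
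&=\rk(M)(|K|-|J|)-\sum_{g\in G}\bigl(\rk V_{g+K}-\rk V_{g+J}\bigr),
\end{align*}
and for $J<K$ define the {\it slope}
\[
\mu(\cM;J,K)=\frac{x(\cM;J,K)}{|K|-|J|}.
\]
The excess is a multiple of $|J|$ and is additive on direct sums. It is also additive along chains of subgroups, so for $J<J'<K$ the slope $\mu(\cM;J,K)$ is a weighted mean of $\mu(\cM;J,J')$ and $\mu(\cM;J',K)$. For a set $A$ we have
\[
x(A;J,K)=|K|-|J|-(|A+K|-|A+J|),
\]
which equals $|A+J|-|J|$ when $A$ lies in one coset of $K$.

For a non-loop $b$ put $A_b^K=\{g\in G: b\in\cl(V_{g+K})\}$ and $A_b=A_b^0$. Part (1) of the next lemma is the contraction step of \cite{SS}.

\begin{lemma}\label{contract}
Let $b$ be a non-loop of $\cM$, and let $J<K$. Then
\begin{enumerate}
\item $A_b+W(\cM/b)\subseteq W(\cM)$;
\item $x(\cM;J,K)=x(\cM/b;J,K)+|K|-|J|-|A_b^K\setminus A_b^J|$.
\end{enumerate}
In particular $\mu(\cM;J,K)\leq \mu(\cM/b;J,K)+1$, and this holds for loops too.
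\end{lemma}
\begin{proof}
Let $g\in A_b$ and let $I$ be a base of $M/b$. Since $b\notin\cl(I)$, some element of $V_g$ lies outside $\cl(I)$, and it extends $I$ to a base of $M$. This gives (1). Contracting $b$ lowers $\rk V_{g+K}$ by one if $g\in A_b^K$, and otherwise leaves it unchanged. This gives (2).
\end{proof}

\begin{lemma}\label{cross}
If $K\not\leq J$, then $\mu(\cM;J\cap K,K)\leq\mu(\cM;J,J+K)$. Suppose that $J\cap K=0$ and that equality holds. If $c\in\cl(V_g)\setminus\cl(V_{g+p})$ with $p\in K$, then $c\notin\cl(V_{g+y})$ for all nonzero $y\in J$.
\end{lemma}
\begin{proof}
Let a coset $Q$ of $J$ be the union of the cosets $Q_1,\ldots,Q_m$ of $J\cap K$. Adding the sets $V_{Q_i+K}$ to $V_Q$ one at a time, we get from submodularity that
\[
\rk V_{Q+K}-\rk V_Q\leq\sum_{i=1}^m\bigl(\rk V_{Q_i+K}-\rk V_{Q_i}\bigr).
\]
Sum over $Q$ and divide by $[K:J\cap K]-1=[J+K:J]-1$ to obtain the first assertion. Now let $J\cap K=0$ and $c\in\cl(V_{g+y})$ with $0\neq y\in J$. Take $Q=g+p+J$, $Q_1=\{g+p+y\}$ and $Q_2=\{g+p\}$. The first step already spans $c$, so the second raises the rank by at most $\rk V_{g+K}-\rk(V_{g+p}\cup c)$. Hence the inequality is strict.
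\end{proof}

\section{Proof of Theorem \ref{main}}

An {\it $H$-system} is a system together with a decomposition $\cP=\cM\oplus\cS$, where $\cS=A_1\oplus\cdots\oplus A_t$, $t\geq0$, and each $A_i$ is a nonempty subset of a coset of $H$. We call $\cM$ the {\it core} and the $A_i$ the {\it blocks}. We write $\cS'\mid\cS$ if $\cS'$ is the direct sum of some of the blocks. For $J\leq H$ define the integer
\[
d_J(\cP)=\frac{|H|-x(\cP;J,H)}{|J|}-1 .
\]
Then
\begin{equation}\label{dx}
x(\cP;J,K)=|K|\bigl(d_K(\cP)+1\bigr)-|J|\bigl(d_J(\cP)+1\bigr)\qquad (J\leq K\leq H).
\end{equation}
We say that $\cP$ has {\it gap} $J$ if $J<H$ and $W(\cP)\cap H=H\setminus J$.

\begin{prop}\label{prop}
Let $\cP=\cM\oplus\cS$ be an $H$-system with gap $J$. Then
\begin{itemize}
\item[(A)] $d_J(\cP)\geq1$;
\item[(B)] $\mu(\cM/e\oplus\cS';J,K)\leq d_J(\cP)$ for every non-loop $e$ of $\cM$, every $\cS'\mid\cS$ and every $K$ with $J<K\leq H$.
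\end{itemize}
\end{prop}

We begin with some auxiliary results. The first one splits a block off the core.

\begin{lemma}\label{peel}
Let $\cP$ have gap $J$. Let $b$ be a non-loop of the core, $Q$ a coset of $H$ with $b\in\cl(V_Q)$, and $Y=\{g\in Q: -g\notin W(\cP/b)+J\}$. If $\emptyset\neq Y\neq Q$, then $\cP'=\cP/b\oplus Y$ has gap $\st(Y)\geq J$, and $d_J(\cP')\leq d_J(\cP)$.
\end{lemma}
\begin{proof}
The set $Y$ is $J$-periodic, so $W(\cP')\cap H=Y-(Q\setminus Y)$, and \eqref{compl} gives the gap. Lemma~\ref{contract}(1), applied modulo $J$, shows that $A_b^J\cap Q\subseteq Y$. Since $Q\subseteq A_b^H$, Lemma~\ref{contract}(2) gives
\[
x(\cP;J,H)\leq x(\cP/b;J,H)+|Y|-|J|=x(\cP';J,H).\qedhere
\]
\end{proof}

We prove Proposition~\ref{prop}, for all groups at once, by induction on the pair $([H:J],r)$ in lexicographic order, where $r$ is the rank of the core. Reducing modulo $J$, we may assume $J=0$. If $r=0$, then $A_1+\cdots+A_t=H\setminus\{0\}$, so (A) is Lemma~\ref{Kneser} and (B) is vacuous. From now on fix $H$ and $r\geq1$, and assume the proposition for all pairs smaller than $(|H|,r)$. Call an $H$-system {\it small} if its core has rank less than $r$.

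\begin{lemma}\label{small}
Let $\cL=\cM'\oplus\cS$ be small, and let $0\neq K\leq H$.
\begin{enumerate}
\item If $T$ is a coset of $K$ with $\emptyset\neq W(\cL)\cap T\neq T$, and $J=\st(W(\cL)\cap T)$, then
$x(\cL;J,K)\leq|W(\cL)\cap T|-|J|\leq|K|-2|J|$.
\item If $\mu(\cL;J,K)\geq1$ for all $J<K$, then $W(\cL)$ is $K$-periodic. If $W(\cL)$ is periodic under no nonzero subgroup of $K$, then $\mu(\cL;0,K)<1$.
\item Suppose that $\cL$ has gap $J$ and $K\not\leq J$. Then for every $\cS'\mid\cS$ and every element $e$ of $\cM'$,
\[
\mu(\cM'\oplus\cS';J,J+K)<1,\qquad \mu(\cM'/e\oplus\cS';J,J+K)\leq d_J(\cL).
\]
Both inequalities also hold with $(J\cap K,K)$ in place of $(J,J+K)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $X=-(T\setminus W(\cL))$. By \eqref{compl}, $\cL\oplus X$ is a $K$-system with gap $J$; if $K\neq H$ we take all of $\cL$ as its core. The induction hypothesis (A) gives $x(\cL;J,K)+|X|-|J|\leq|K|-2|J|$, as required.

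(2) The first assertion follows from (1). For the second, apply (1) repeatedly to get a chain from $K$ down to $0$ with all slopes less than $1$.

(3) Modulo $J$, the set $W(\cM'\oplus\cS')$ is periodic under no nonzero subgroup of $H/J$. So the first inequality follows from (2), whose proof is valid over $G/J$. The second is the induction hypothesis (B) if $e$ is a non-loop, and follows from the first and (A) if $e$ is a loop. The last assertion follows from Lemma~\ref{cross}.
\end{proof}

\begin{lemma}\label{two}
Let $\cL$ be small and $K\leq H$. Let $Y,Z$ be finite sets such that $Y+Z+W(\cL)$ is not $K$-periodic, and put $F=Y\cup Z$. Then there is a subgroup $J$ with $K\cap\st(Y)\leq J<K$ such that $x(\cL;J,K)\leq|K|-2|J|$, and either
\[
x(\cL;J,K)\leq|F+K|-|F+J|\qquad\mbox{or}\qquad 2x(\cL;J,K)\leq|F+K|-|F| .
\]
\end{lemma}
\begin{proof}
Choose cosets $T,T'$ of $K$, meeting $Y$ and $Z$ respectively, such that $T+T'+W(\cL)$ includes a coset of $K$ not contained in $Y+Z+W(\cL)$. If each of $T,T'$ meets both $Y$ and $Z$, we may interchange them, and so we assume in that case that
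\[
|Y\cap T|+|Z\cap T'|\geq|Y\cap T'|+|Z\cap T|.
\]
Lemma~\ref{small}(1), applied to $\cL\oplus(Y\cap T)\oplus(Z\cap T')$, gives a subgroup $J$ with $K\cap\st(Y)\leq J<K$ and
\[
x(\cL;J,K)\leq|K|-|(Y\cap T)+J|-|(Z\cap T')+J|\leq|K|-2|J| .
\]
If $T=T'$ or $Z\cap T=\emptyset$, the middle term is at most $|T\setminus(F+J)|$. If $Y\cap T'=\emptyset$, it is at most $|T'\setminus(F+J)|$. In the remaining case, twice the middle term is at most $|T\setminus F|+|T'\setminus F|\leq|F+K|-|F|$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{prop}.}
Let $\cP=\cM\oplus\cS$ have gap $0$ and core of rank $r$, and put $d=d_0(\cP)$. The symbols $V_g$, $\cl$ and $A_b$ now refer to $\cM$.

We first saturate. Consider all ways of extending the matroid, without raising its rank, and enlarging the sets $V_g$, such that $\rho_H(\cM)$ is unchanged and still $0\notin W(\cP)$. On this family $\rho_0(\cM)$ is bounded. If it rises by $\Delta$, then $d$ drops by $\Delta$. By submodularity, $\rho_0(\cM/e)$ then rises by some $\Delta'\leq\Delta$, and $\rho_K(\cM/e)$ rises by at most $\Delta'$. Hence $\mu(\cM/e;0,K)$ drops by at most $\Delta$. So it suffices to prove (A) and (B) when $\rho_0(\cM)$ is maximal.

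Next, for each $g$ with $\rk V_g\geq1$ we add three new elements freely to the flat spanned by $V_g$ (principal extensions, \cite[Section 7.2]{Ox}), without giving them weights. We call them {\it free on $V_g$}. Such an element $c$ lies in the closure of a set $Z\not\ni c$ if and only if $V_g\subseteq\cl(Z)$.

Let $b$ be a non-loop and $Q$ a coset of $H$ with $b\in\cl(V_Q)$. Adding $b$ to $V_g$ adjoins the set $g+W(\cP/b)$ to $W(\cP)$. Therefore maximality and Lemma~\ref{contract}(1) give
\begin{equation}\label{sat}
A_b\cap Q=\{g\in Q: -g\notin W(\cP/b)\}.
\end{equation}
In particular, if $K\leq H$ and $W(\cP/b)$ is $K$-periodic, then so is $A_b$.

A {\it pivot} is a pair $(b,Q)$ as above with $\emptyset\neq A_b\cap Q\neq Q$. We denote it simply by $b$, and put
\[
Y_b=A_b\cap Q,\qquad H_b=\st(Y_b),\qquad \cP_b=\cP/b\oplus Y_b,\qquad \delta_b=d_{H_b}(\cP_b).
\]
By Lemma~\ref{peel} and induction, $\cP_b$ is small, has gap $H_b$, and satisfies
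\begin{equation}\label{pivot}
\delta_b\geq1,\qquad d_0(\cP_b)\leq d .
\end{equation}
If $0\neq K\leq H$, then $W(\cP)$ is not $K$-periodic, so some $A_b$ is not. Hence there is a pivot with $K\not\leq H_b$.

Let $b$ be such a pivot, and let $e$ be a non-loop for which $A_e$ is $K$-periodic. Then $\{e,b\}$ is an independent pair. Put
\[
B=B(b,e,K)=\{g\in Y_b+K: b\in\cl(V_g\cup e)\}\supseteq Y_b .
\]
Lemma~\ref{contract}(2), applied to $\cM/e$, shows that for $J\leq K$,
\begin{equation}\label{holes}
x(\cM/e;0,J)\leq x(\cM/eb;0,J)+|J|-1-(|B+J|-|B|).
\end{equation}
If $g\in B\setminus Y_b$, then $e\in\cl(V_g\cup b)\setminus\cl(V_g)$ by the exchange property. Two applications of Lemma~\ref{contract}(1) now give
\begin{equation}\label{miss}
0\notin Y_b+(B\setminus Y_b)+W(\cP/eb).
\end{equation}

\medskip
\noindent{\bf Claim 1.} {\it In this situation, let $a\in Y_b$ and $p\in K$ satisfy $a+p\in B\setminus Y_b$. Then $e\notin\cl(V_a)$. If moreover $e\notin\cl(V_{a+H_b})$, then one of the following holds.
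\begin{itemize}
\item[(F)] $\delta_b\geq2$, and $\mu(\cM/eb\oplus\cS';H_b,H_b+J)\leq\delta_b-1$ for all $\cS'\mid\cS$ and all $J\leq H$ with $J\not\leq H_b$.
\item[(S)] $-a\in Y_b+W(\cP/eb)$, so the sumset in \eqref{miss} contains $p$.
\end{itemize}}

Since $a+p\notin A_e$ and $A_e$ is $K$-periodic, we have $a\notin A_e$. Suppose that $e\notin\cl(V_{a+H_b})$ and that (S) fails. In the core $\cM/b$ of $\cP_b$, add $e$ to $V_a$. This adjoins the $H_b$-periodic set $a+Y_b+W(\cP/eb)$ to the weight set. That set misses $0$, so the gap is still $H_b$. The value of $\rho_H$ is unchanged because $e\in\cl(V_{a+p}\cup b)$. The value of $\rho_{H_b}$ rises by one because $e\notin\cl(V_{a+H_b})=\cl(V_{a+H_b}\cup b)$. Thus $d_{H_b}$ drops to $\delta_b-1$, while the contraction by $e$ is unaffected. Now (F) follows from the induction hypothesis. This proves {\bf Claim 1}.

\medskip
Suppose that $d\geq1$ and (B) fails. Choose a counterexample $(e,\cS',K)$ with $K$ minimal. Since slopes combine as weighted means,
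\begin{equation}\label{viol}
\mu(\cM/e\oplus\cS';J,K)>d\qquad\mbox{for all } J<K .
\end{equation}
By Lemma~\ref{small}(2) and \eqref{sat}, $A_e$ is then $K$-periodic. In each of the following two cases we prove $d\geq1$, and then show that \eqref{viol} is impossible.

\medskip
\noindent{\bf Case 1.} Some pivot $b$ has $H_b=0$.

By \eqref{pivot}, $d\geq\delta_b\geq1$. Assume \eqref{viol}, and put $B=B(b,e,K)$ and $\cL=\cM/eb\oplus\cS'$. We show by induction on $|J|$ that
\begin{equation}\label{c1}
x(\cL;0,J)\leq(d-1)(|J|-1)+|B+J|-|B|\qquad\mbox{for all } J\leq K .
\end{equation}
For $J=K$, this and \eqref{holes} contradict \eqref{viol}.

Let $J\neq0$. First suppose that $B\cap(Y_b+J)=Y_b$. Then $|B+J|-|B|\geq|Y_b+J|-|Y_b|$. Lemma~\ref{small}(3) for $\cP_b$ gives $x(\cL\oplus Y_b;0,J)\leq d(|J|-1)$, and \eqref{c1} follows.

Otherwise Claim~1 applies with some $p\in J$. Alternative (F) gives \eqref{c1} at once. Under (S), the set $Y_b+(B\setminus Y_b)+W(\cL)$ is not $J$-periodic, by \eqref{miss}. Let $J'<J$ be the subgroup provided by Lemma~\ref{two}, with $F=B$, and put $\xi=x(\cL;J',J)\leq|J|-2|J'|$. If $d\geq2$, or if $\xi\leq|B+J|-|B+J'|$, then \eqref{c1} for $J$ follows from \eqref{c1} for $J'$. In the remaining case $d=1$ and $0<2\xi\leq|B+J|-|B|$. Then Lemma~\ref{small}(3) gives $x(\cL;0,J')\leq|J'|-1<\xi$, since $\xi$ is a positive multiple of $|J'|$. Hence $x(\cL;0,J)<2\xi$, and \eqref{c1} holds again.

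\medskip
\noindent{\bf Case 2.} Every pivot $b$ has $H_b\neq0$.

Let $D$ be the maximum of $d_K(\cP_b)$ over all pivots $b$ and all $0\neq K\leq H$. Then $1\leq\delta_b\leq D$ for every pivot $b$.

\medskip
\noindent{\bf Claim 2.} {\it Either $d\geq D+1$, or $d=D\geq r-1$.}

Assume $d\leq D$. Suppose that $b$ is a pivot, $K\neq 0$ and $d_K(\cP_b)=D$. By \eqref{pivot}, $d_J(\cP_b)\leq D$ for all $J<K$. So \eqref{dx} gives $\mu(\cP_b;J,K)\geq D+1$. Since a block has slope at most $1$, we obtain
\begin{equation}\label{ext}
\mu(\cP/b;J,K)\geq D\qquad\mbox{for all } J<K ,
\end{equation}
and equality requires $d_J(\cP_b)=D$. As before, it follows that $A_b$ is $K$-periodic.

Choose a pivot $e$ and $K\neq0$ with $d_K(\cP_e)=D$ and $|K|$ as small as possible. Put $\cN=\cP/e$. Then
\begin{equation}\label{E}
\mu(\cN;J,K)\geq D\mbox{ for all }J<K,\mbox{ with equality only if }J=0\mbox{ and }d=D .
\end{equation}
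Also $|H_b|\geq|K|$ for every pivot with $\delta_b=D$. For every pivot $b$ and every $J\leq K$ with $J\not\leq H_b$, Lemmas~\ref{contract} and \ref{small}(3) give
\begin{equation}\label{step}
\mu(\cN;J\cap H_b,J)\leq\delta_b+1\leq D+1 .
\end{equation}
Call $J\leq K$ {\it admissible} if $x(\cN;J,K)\leq(D+1)(|K|-|J|)$. Then $K$ is admissible. If $J$ is admissible, then so is every $J'<J$ with $\mu(\cN;J',J)\leq D+1$, and in particular so is $J\cap H_b$. We proceed in four steps.

\medskip
\noindent{\it Step 1. For each admissible $J\neq0$ there are a pivot $k$, $a\in Y_k$ and $p\in J$ such that $a+p\in B(k,e,K)\setminus Y_k$ and $e\notin\cl(V_{a+H_k})$.}

Let $P$ be a minimal nonzero admissible subgroup of $J$. As $W(\cP)$ is not $P$-periodic, there are $g\in G$ and $p\in P$ with $V_g\not\subseteq\cl(V_{g+p})$. Choose them with $\rk V_g$ maximal, and let $k$ be free on $V_g$. Then $(k,g+H)$ is a pivot, $g\in Y_k$ and $g+p\notin Y_k$. So $p\notin H_k$, and $P\cap H_k=0$ by the minimality of $P$.

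For $y\in H_k$, the set $V_g$ lies in $\cl(V_{g+y})$ but not in $\cl(V_{g+y+p})$. Thus $V_{g+y}\not\subseteq\cl(V_{g+y+p})$, and the choice of $g$ forces $\cl(V_{g+y})=\cl(V_g)$. Hence $\cl(V_{a+H_k})=\cl(V_a)$ for all $a\in g+H_k$. By the first assertion of Claim~1, it now suffices to show that $g+p+H_k$ meets $B=B(k,e,K)$.

Suppose that it does not. Then $|B+P|-|B|\geq|H_k|$. If $\delta_k<D$, then \eqref{step} and \eqref{E} give $K\cap H_k=0$. In that case \eqref{holes} and Lemma~\ref{small}(3) yield $\mu(\cN;0,K)<\delta_k+1\leq D$, contrary to \eqref{E}. So $\delta_k=D$, and $|H_k|\geq|K|$. Using the admissibility of $P$, together with \eqref{holes} and Lemma~\ref{small}(3) for $P$, we get
\[
x(\cN;0,K)\leq(D+1)(|K|-|P|)+(D+1)(|P|-1)-|K|=D(|K|-1)-1 .
\]
This again contradicts \eqref{E}, and completes Step 1.

\medskip
Fix $k$ as in Step~1 for $J=K$, and put
\[
\cL=\cP/ek,\qquad B=B(k,e,K),\qquad \hat K=K+H_k .
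\]
Claim~1 applies to $k$. If (S) holds, then $W(\cL)$ is not $K$-periodic. By Lemma~\ref{small}(2), $\mu(\cN;J,K)<2$ for some $J<K$, and so $D=1$ by \eqref{E}.

\medskip
\noindent{\it Step 2. If $D=1$, then $x(\cL;0,J)\leq2(|J|-1)$ for every admissible $J$.}

By induction, it suffices to find for each admissible $J\neq0$ an admissible $J'<J$ with $\mu(\cL;J',J)\leq2$. Let $(b,Q)$, $a$ and $p\in J$ be given by Step~1 for $J$. Since $\delta_b=1$, alternative (S) holds for them. Hence the set
\[
C=\{g\in Q:-g\notin W(\cP_b/e)\}
\]
contains $a+p$, by \eqref{miss}, but does not contain $a$. Apply Lemma~\ref{peel} to $\cP_b$, $e$ and $Q$. It shows that $\cP'=\cP/eb\oplus Y_b\oplus C$ has gap $H'=\st(C)\geq H_b$, and that $d_{H_b}(\cP')\leq1$. Note that $p\notin H'$.

By Lemma~\ref{small}(3), $x(\cP_b/e;H_b,H')\leq|H'|-|H_b|$. Therefore $x(\cP';H_b,H')\leq2(|H'|-|H_b|)$, and \eqref{dx} gives $d_{H'}(\cP')\leq1$. Put $J'=J\cap H'<J$. Lemma~\ref{small}(3) for $\cP'$ now gives
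\[
\mu(\cN/b;J',J)<1\qquad\mbox{and}\qquad\mu(\cL/b;J',J)\leq1 ,
\]
since $\cL/b=(\cN/b)/k$. By Lemma~\ref{contract}, the first inequality shows that $J'$ is admissible, and the second gives $\mu(\cL;J',J)\leq2$.

\medskip
\noindent{\it Step 3. We have $K\cap H_k=0$, $d=\delta_k=D$ and $\mu(\cL;0,K)=\mu(\cL;H_k,\hat K)$.}

We first find $\hat J$ with $H_k\leq\hat J<\hat K$ and $\mu(\cL;\hat J,\hat K)\leq\delta_k-1$. Under (F), take $\hat J=H_k$.

Under (S) we have $\delta_k=D=1$, so $|H_k|\geq|K|$. Apply Lemma~\ref{two} to the subgroup $\hat K$, with $Y=Y_k$ and $Z=(B\setminus Y_k)+H_k$. Here $F=B+H_k\supseteq B$ and $F+\hat K=B+K$. We obtain $\hat J$ with $H_k\leq\hat J<\hat K$ such that $\xi=x(\cL;\hat J,\hat K)$ satisfies
\[
\xi\leq|\hat K|-2|\hat J|\qquad\mbox{and}\qquad \xi\leq|B+K|-|B| .
\]
We must show that $\xi\leq0$. Suppose not. Then $\xi\geq|\hat J|$, and so $[\hat K:\hat J]\geq3$. Put $J=K\cap\hat J$ and $m=[\hat K:K]=[\hat J:J]$. Then
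\[
m=[H_k:K\cap H_k]\geq[K:J]=[\hat K:\hat J]\geq3 .
\]
Lemma~\ref{cross} gives $x(\cL;J,K)\leq\xi/m$ and $\mu(\cL;J,K)<1$. In particular $J$ is admissible. Moreover $\xi-\xi/m\geq(m-1)|J|\geq2|J|$. By \eqref{holes} and Step~2,
\[
x(\cN;0,K)\leq2(|J|-1)+\xi/m+|K|-1-\xi<|K|-1 ,
\]
contrary to \eqref{E}. So the required $\hat J$ exists in both cases.

With $J=K\cap\hat J$, we now have
\[
D\leq\mu(\cN;J,K)\leq\mu(\cL;J,K)+1\leq\mu(\cL;\hat J,\hat K)+1\leq\delta_k\leq D .
\]
Equality holds throughout. By \eqref{E}, $J=0$ and $d=D$. Hence $\hat J=H_k$, and Step~3 follows.

\medskip
\noindent{\it Step 4. For all $g\in G$ and $p\in K$ we have $V_g\subseteq\cl(V_{g+p}\cup\{e,k\})$.}

Suppose that this fails for $g$ and $p$, and let $c\notin\{e,k\}$ be free on $V_g$. Then $c\notin\cl(V_{g+p}\cup\{e,k\})$, so $(c,g+H)$ is a pivot. The equality of slopes in Step~3 passes to the direct summand $\cM/ek$ of $\cL$. By Lemma~\ref{cross},
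\[
c\notin\cl(V_{g+y}\cup\{e,k\})\qquad\mbox{for all nonzero }y\in H_k .
\]
In particular $H_c\cap H_k=0$. As $\delta_k=D$, inequality \eqref{ext} applies to $k$ and $H_k$, and $A_k$ is $H_k$-periodic. The set $B'=B(c,k,H_k)$ meets $g+H_k$ only in $g$, so $\eta=|B'+H_k|-|B'|\geq|H_k|-1$.

Put $\cL'=\cP/kc$. By \eqref{ext} and \eqref{holes},
\[
D(|H_k|-1)\leq x(\cL';0,H_k)+|H_k|-1-\eta .
\]
On the other hand, $\mu(\cL';0,J)\leq\delta_c\leq D$ for all $0\neq J\leq H_k$, by Lemma~\ref{small}(3). Therefore
\[
\eta=|H_k|-1\qquad\mbox{and}\qquad\mu(\cL';0,H_k)=\delta_c=D .
\]
It follows that $\mu(\cL';J,H_k)\geq D$ for all $J<H_k$. So $W(\cL')$ is $H_k$-periodic. Thus neither (F) nor (S) can hold for the triple $(c,k,H_k)$ in place of $(b,e,K)$.

Fix $0\neq p'\in H_k$, and let $a=g+y$ with $0\neq y\in H_c$. Such $y$ exists because we are in Case~2. Since $\eta=|H_k|-1$, the whole coset $a+H_k$ lies in $B'$. Since $g+p'\notin Y_c$, we get $a+p'\in B'\setminus Y_c$. Claim~1 now shows that $k\notin\cl(V_a)$, but $k\in\cl(V_{g+H_c})$. As $c\in\cl(V_a)$, we have $V_g\subseteq\cl(V_a)$, and so $k\notin\cl(V_g)$ as well.

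All the sets $V_{g'}$ with $g'\in g+H_c$ span $c$. Hence, in the system $\cM/c$, the coset $g+H_c$ lies in $A_k^{H_c}\setminus A_k^0$. By Lemma~\ref{contract}(2) and Lemma~\ref{small}(3) for $\cP_k$,
\[
x(\cP/c;0,H_c)\leq x(\cL';0,H_c)-1<D(|H_c|-1).
\]
This contradicts \eqref{ext}, because $\delta_c=D$. Step~4 is proved.

\medskip
By Step~4, $\mu(\cM/ek;0,K)=r-2$. If (F) holds for $k$, then taking $\cS'$ empty in (F) and using Lemma~\ref{cross} gives $r-2\leq D-1$. If (S) holds, then $W(\cM/ek)$ is not $K$-periodic, and Step~4 forces $r-2=0$. In both cases $d=D\geq r-1$. This proves {\bf Claim 2}.

\medskip
In particular $d\geq1$, which is (A). Now let $(e,\cS',K)$ satisfy \eqref{viol}.

\medskip
\noindent{\bf Subcase 2.1.} $d\geq D+1$.

Take a pivot $b$ with $K\not\leq H_b$. Lemmas~\ref{contract} and \ref{small}(3) give $\mu(\cM/e\oplus\cS';K\cap H_b,K)\leq\delta_b+1\leq d$, contrary to \eqref{viol}.

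\medskip
\noindent{\bf Subcase 2.2.} $d\geq r-1$.

Let $0\neq s\in K$. Choose a base of $\cM$, weights of its elements, and an element of $W(\cS)$, with total sum $s$. No element of this base is equal or parallel to $e$. Indeed, $A_e$ is $K$-periodic, so we could otherwise subtract $s$ from that weight and get $0\in W(\cP)$. Hence the fundamental circuit of $e$ contains two elements $b,b'$ of the base. Let $U$ be the rest of the base, and $u$ the sum of its chosen weights. Put
\begin{align*}
F&=\{g: V_g\not\subseteq\cl(U\cup e)\},\\
Y&=\{g: b\in\cl(U\cup V_g)\},\\
Z&=\{g\in F: V_g\not\subseteq\cl(U\cup b)\}.
\end{align*}
Since $U\cup\{b,e\}$ and $U\cup\{b',e\}$ are bases, $Y\cup Z=F$, and the chosen weights of $b$ and $b'$ lie in $Y$ and $Z$ respectively. By Lemma~\ref{contract}(1), $Y+Z+u\subseteq W(\cM)$. So $Y+Z+W(\cS)$ contains $s-u$ but not $-u$. Therefore $Y+Z+W(\cS')$ is not $K$-periodic.

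Contracting the $r-2$ elements of $U$ in $\cM/e$ leaves a system of rank one with the same excess as $F$. Thus, for all $J<K$,
\[
x(\cM/e;J,K)\leq(r-1)(|K|-|J|)-(|F+K|-|F+J|),
\]
and \eqref{viol} gives
\begin{equation}\label{last}
x(\cS';J,K)>|F+K|-|F+J|\qquad\mbox{for all }J<K .
\end{equation}
Lemma~\ref{two}, applied to $\cS'$, now provides $J<K$ such that $\xi=x(\cS';J,K)$ satisfies $0<2\xi\leq|F+K|-|F|$. The set $W(\cS')$ is periodic under no nonzero subgroup of $H$, so Lemma~\ref{small}(2) gives $x(\cS';0,J)<|J|\leq\xi$. Hence $x(\cS';0,K)<|F+K|-|F|$, contrary to \eqref{last}.

Thus (A) and (B) hold in both cases, and the induction is complete. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{local}.}
If $T\subseteq w(M)$, then $J=K$ and the two sides are equal. Otherwise put $X=-(T\setminus w(M))$, and let $\cM$ be the system of $M$ and $w$. By \eqref{compl}, $\cM\oplus X$ is a $K$-system with gap $J$. Proposition~\ref{prop}(A) gives
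\[
|J|\rho_J-|K|\rho_K+|X|-|J|\leq|K|-2|J| ,
\]
which is the assertion, since $|K|-|X|=|w(M)\cap T|$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
If $G$ is finite, take $K=T=G$ in Theorem~\ref{local} and note that $\rho_G=0$.

In general, put $W=w(M)$. After factoring out $\st(W)$ and passing to the subgroup generated by the weights, we may assume that $\st(W)=0$ and that $G$ is finitely generated. There is then a homomorphism $\varphi$ of $G$ onto a finite group that is injective on the finite set $w(E)\cup(W+W-W)$. It preserves $|W|$ and $\rho_0$. An element of $\st(\varphi(W))$ has the form $\varphi(g)$ with $g\in W-W$, and injectivity gives $W+g=W$, so $g=0$. Hence $\st(\varphi(W))=0$, and the finite case applies. \qed

\medskip
We close with a remark.

\begin{remark}
Theorem~\ref{local} gives a test for periodicity that uses only ranks. If $|K|(\rho_K+1)\leq|J|(\rho_J+1)$ for all $J\leq K$, then every coset of $K$ that meets $w(M)$ is contained in $w(M)$. So $w(M)$ is $K$-periodic, whatever its size.
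\end{remark}

\end{document}
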